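\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{secnumber}[theorem]{}
\numberwithin{equation}{theorem}
\def\cG{\check G}\def\cD{\mathscr D}\def\cO{\mathscr O}\def\cH{\mathcal H}
\def\cA{\mathscr A}\def\cL{\mathscr L}\def\cC{\mathcal C}\def\cV{\mathcal V}
\def\oK{\overline K}\def\Gm{\mathbb G_m}\def\fg{\mathfrak g}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Hk}{Hk}\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Tr}{Tr}
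\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\ad}{ad}

\title{Frobenius structures on automorphic $\mathscr D$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the de Rham geometric Langlands correspondence preserves Frobenius structures. Let $X$ be a smooth projective curve of genus $\ge2$ over $W(\mathbb F_q)$ and $G$ a split adjoint group with Coxeter number $h$, and assume $p>2h-2$. If an irreducible $\cG$-connection on $X$ has a Frobenius structure, then its automorphic $\cD$-module converges $p$-adically on the very stable locus of $\Bun_G$, and its completion is a pure holonomic arithmetic $\cD$-module. This applies to the quantum Hitchin system of an oper with Frobenius structure. When the monodromy is Zariski dense, we identify the completion with the $p$-adic companion of the $\ell$-adic Hecke eigensheaf. The corresponding cusp form is therefore the Frobenius trace of an algebraic differential equation in characteristic zero.
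\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Differential equations and automorphic forms}

\begin{secnumber}
Dwork \cite{Dw} discovered that the Bessel equation is $p$-adically isomorphic to its Frobenius pullback, and that the traces of this isomorphism are Kloosterman sums. Xu and Zhu \cite{XZ} extended this to reductive groups by means of the geometric Langlands correspondence. They carry out one construction twice, with algebraic $\cD$-modules in characteristic zero and with arithmetic $\cD$-modules in characteristic $p$, and prove that the results agree $p$-adically. Xu and Yi \cite{XY} did the same for $\theta$-connections and Airy connections.

All these examples are rigid. The Hecke eigensheaf is an exponential module on a single orbit, so its Frobenius structure is visible from the start.
\end{secnumber}

\begin{secnumber}
On a projective curve of genus $\ge2$, local systems have moduli and eigensheaves have large rank. In characteristic zero, the geometric Langlands equivalence \cite{GLC} attaches to each irreducible $\cG$-connection $\sigma$ a holonomic $\cD$-module $A_\sigma$ on $\Bun_G$. When $\sigma$ is an oper, this is the quantum Hitchin system of Beilinson and Drinfeld \cite{BD}.

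In characteristic $p$, Gaitsgory and Raskin \cite{GR} proved the $\ell$-adic equivalence over a union of components of the stack of local systems, and the preprint \cite{Op} treats all components. For $p$-adic coefficients there is Abe's correspondence for $\GL_n$ at the level of functions \cite{Abe}, while a geometric theory is still at the stage of foundations (see \cite{Qin}).

It is natural to ask whether the comparison of Xu and Zhu holds without rigidity: \emph{if $\sigma$ has a Frobenius structure, does $A_\sigma$ have one, and is its trace the automorphic form?} We answer this question in the unramified case.
\end{secnumber}

\subsection{The non-rigid case}

\begin{secnumber}\label{setting}
Let $k=\mathbb F_q$, $R=W(k)$ and $K=R[1/p]$. Let $X$ be a smooth projective $R$-curve with geometrically connected fibers of genus $g\ge2$. Let $G$ be a split adjoint group, $h$ the largest Coxeter number of its simple factors, and $\cG$ the dual group over $\oK$. \emph{We assume throughout that $p>2h-2$.}

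We write $\Bun$ for the $R$-stack of $G$-bundles on $X$. The open substack $\Bun^{\rm vs}$ of \emph{very stable} bundles consists of those with no nonzero nilpotent Higgs field. For irreducible $\sigma$, the module $A_\sigma$ is a vector bundle with connection on $\Bun^{\rm vs}_{\oK}$. Its rank is $r=\prod_i d_i^{(2d_i-1)(g-1)}$, where the $d_i$ are the degrees of $G$.

A \emph{Frobenius structure} on a $\cG$-connection $\sigma$ on $X_{\oK}$ means that the associated connections $\sigma_V$ are convergent isocrystals on $X_k$, and that we are given a tensor isomorphism $\varphi:F^*\sigma\xrightarrow{\sim}\sigma$, where $F$ is the $q$-Frobenius. By rigid GAGA, every $\cG$-valued $F$-isocrystal on $X_k$ arises in this way.

For an algebraic $\cD$-module $M$ we write $M^\dagger=\cD^\dagger\otimes_{\cD}M$ for its $p$-adic completion. This operation can lose everything: it kills the connection $d-dx/p$.
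\end{secnumber}

\begin{theorem}[\ref{proof A}]\label{thm A}
Let $\sigma$ be an irreducible $\cG$-connection on $X_{\oK}$ with a Frobenius structure.

\textnormal{(i)} The connection $A_\sigma$ defines a convergent isocrystal of rank $r$ on $\Bun_k^{\rm vs}$.

\textnormal{(ii)} The completion $A_\sigma^\dagger$ underlies a semisimple holonomic arithmetic $\cD$-module $\cA_\sigma$ of finite length on $\Bun_k$, unique up to isomorphism. After a finite extension of $k$, it has a Frobenius structure which is pure of weight zero. In particular the isocrystal in \textnormal{(i)} underlies an overconvergent $F$-isocrystal.

\textnormal{(iii)} For every representation $V$ of $\cG$, the Hecke functor satisfies $\Hk_V(\cA_\sigma)\simeq\cA_\sigma\boxtimes\sigma_V$.
\end{theorem}

\begin{coro}
If a $\cG$-oper on $X_{\oK}$ has a Frobenius structure, then so does its quantum Hitchin system, for some power of $F$.
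\end{coro}

Such opers exist for every $\cG$. One can start from the canonical liftings of S.~Mochizuki \cite{MoS} and use the principal $\mathrm{SL}_2$. Our second result computes the traces.

\begin{theorem}[\ref{proof B}]\label{thm B}
Assume moreover that the differential Galois group of $\sigma$ is $\cG$. Fix $\ell\ne p$ and an isomorphism $\oK\simeq\overline{\mathbb Q}_\ell$, and let $\sigma_\ell$ be the $\ell$-adic companion of $(\sigma,\varphi)$.

\textnormal{(i)} The module $\cA_\sigma$ is simple on each connected component of $\Bun_k$.

\textnormal{(ii)} It has a Frobenius structure over $k$ for which it is the companion of the Whittaker normalized eigensheaf of $\sigma_\ell$. The isomorphisms in \ref{thm A}\textnormal{(iii)} can be chosen compatible with Frobenius.

\textnormal{(iii)} Its trace function $f_\sigma$ on $\Bun(k)$ is a nonzero cuspidal Hecke eigenform, with eigenvalue $\Tr(\varphi_x,V)$ at $(V,x)$.
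\end{theorem}

\begin{secnumber}
This gives a formula of Dwork's type for cusp forms. Take a small affine chart $S$ of $\Bun^{\rm vs}$ with a lifting $F$ of Frobenius, and write $A_\sigma|_S$ as $d+\Omega$. There is an invertible $r\times r$ matrix $\Phi$ of $p$-adic analytic functions on the tube of $S_k$ such that
\[
d\Phi+\Omega\Phi=\Phi\,F^*\Omega,\qquad f_\sigma(a)=\Tr\Phi(\widetilde a)\quad(a\in S(k)),
\]
where $\widetilde a$ is the Teichm\"uller lifting. The algebraic equation depends on the lifting $X$ of $X_k$, but by \ref{thm B}(ii) the $F$-isocrystal does not.
\end{secnumber}

\begin{rem}
(i) We do not use \cite{Op}. Theorem \ref{thm A} uses no $\ell$-adic geometric Langlands theory, and theorem \ref{thm B} uses the $\ell$-adic equivalence only for multiplicity one. We thus reprove the existence of the $\ell$-adic eigensheaf of $\sigma_\ell$. Conversely, \cite{Op} and the theory of companions would produce some arithmetic eigenmodule, but would not relate it to $A_\sigma$.

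(ii) We assert the Hecke property for each $V$ separately, and do not discuss its compatibility with tensor products. We do not treat ramification or the primes $p\le 2h-2$.
\end{rem}

\subsection{Strategy of the proof and plan}

\begin{secnumber}
Completion commutes with smooth pullback and projective direct image. The proof has three steps.

(a) We realize $A_\sigma$ inside a Gauss--Manin system for a projective morphism from a \emph{smooth} $R$-stack to $\Bun$. We cut it out by Schur functors of the averaging functors of \cite{FGV}. The idea of reaching eigensheaves from motivic objects through the spectral action appears in \cite{Fa}. The difficulty here is that $\Bun$ is not separated and resolution of singularities is unavailable over $R$. We overcome it by showing that the weighted blow-up of $\Bun$ along a deep Harder--Narasimhan stratum retracts smoothly onto the complement of that stratum. This builds on the contraction of these strata found by Drinfeld and Gaitsgory \cite{DG}. Contraction arguments also underlie the $\ell$-adic specialization in \cite{GR}.

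(b) We show that completion does not decrease the rank of $A_\sigma$. If the connection were too large $p$-adically, its leading term would be a Higgs field in characteristic $p$, and a Hecke modification would transfer an eigenvalue of this field to $\sigma$. This is a $p$-adic form of the singular support arguments of \cite{NY} and \cite[\S20]{AGKRRV}, with the characteristic varieties of \cite{AW}. Frobenius descent then improves integrality to convergence.

(c) We prove simplicity by computing one extreme multiplicity in both the de Rham and the $\ell$-adic theories.
\end{secnumber}

\begin{secnumber}
Section 2 contains the general results on completion. Section 3 constructs the smooth models over $R$. Theorem \ref{thm A} is proved in section 4 and theorem \ref{thm B} in section 5.

A \emph{chart} of a smooth $R$-stack is a smooth morphism to it from a quasi-projective $R$-scheme. Smooth pullbacks are normalized to be exact. Coefficients are in $\oK$, and $L$ denotes a finite extension of $K$ over which the objects at hand are defined. An \emph{arithmetic module} is an object of Abe's category of holonomic modules \cite{Abe}. We use the formalism reviewed in \cite[\S2]{XZ} and the geometric Satake equivalence of \cite[\S3]{XZ}. Simplicity and semisimplicity always refer to objects without their Frobenius structure.
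\end{secnumber}

\section{Complements on arithmetic $\cD$-modules}

\subsection{Completion and specialization}

\begin{secnumber}
Let $S$ be a smooth quasi-projective $R$-scheme with $p$-adic completion $\widehat S$, and let $M$ be a coherent $\cD$-module on $S_L$. With Berthelot's rings \cite{Be96}, we put
\[
M^{(m)}=\widehat\cD^{(m)}_{\widehat S,\mathbb Q}\otimes_{\cD_{S_K}}M,\qquad M^\dagger=\varinjlim M^{(m)}.
\]
A vector bundle with connection $\cL$ on $S_L$ is \emph{convergent} if it has an $\cO$-coherent $\cD^{(m)}$-lattice for every $m$. In that case $\cL^{(m)}=\cL^\dagger$ is the convergent isocrystal obtained by restricting $\cL$ to the tube of $S_k$.
\end{secnumber}

\begin{lemma}\label{completion}
The functors $M\mapsto M^{(m)}$ and $M\mapsto M^\dagger$ are exact. They commute with smooth pullback, with projective direct image, and with tensor product by a convergent connection.
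\end{lemma}

\begin{proof}
The ring $\cD^{(m)}$ is noetherian with flat completion, and $M^{(m)}=\widehat\Lambda[1/p]$ for any coherent $\cD^{(m)}$-lattice $\Lambda$. This gives exactness. Smooth pullback and tensor product by an $\cO$-coherent lattice commute with completion of lattices. For direct images, resolve $\Lambda$ by modules induced from coherent $\cO$-modules. For these the assertion is the theorem on formal functions. Finally pass to the limit in $m$ (cf.\ \cite[\S\S3.5, 4.3]{Be02}).
\end{proof}

\begin{secnumber}
An arithmetic module $N$ on $S_k$ is realized on a projective formal scheme containing $\widehat S$. Restricting it to $\widehat S$ gives a coherent $\cD^\dagger$-module $\res(N)$. By construction $\res$ commutes with duality, with local cohomology, and with the operations in \ref{completion}.
\end{secnumber}

\begin{lemma}\label{ff}
The functor $\res$ is fully faithful on semisimple arithmetic modules.
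\end{lemma}

\begin{proof}
Let $N,N'$ be simple. Neither $\res(N)$ nor $\res(N')$ has a nonzero submodule with smaller support. Applying this to the image of a morphism and of its dual, we see that a nonzero morphism exists only if the supports coincide, and that it is determined on a dense open subset of the support.

There $N,N'$ are overconvergent isocrystals, with Frobenius structures for some power of $F$. The space $H$ of morphisms between the convergent isocrystals is finite dimensional and has a linear Frobenius action. The evaluation $H\otimes N\to N'$ commutes with Frobenius. It is therefore overconvergent, since restriction from overconvergent to convergent $F$-isocrystals is fully faithful \cite{Ke}.
\end{proof}

\begin{definition}
Let $\mathcal Y$ be a smooth $R$-stack. Let $M$ be a holonomic complex on $\mathcal Y_{\oK}$ which is, on each chart, a direct sum of shifted semisimple modules. Let $N$ be an arithmetic complex on $\mathcal Y_k$ which is pure on each quasi-compact open substack, for a Frobenius structure over some finite extension of $k$. We say that $M$ \emph{specializes} to $N$, and write $M\leadsto N$, if
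\[
(\cH^iM)^\dagger\simeq\res(\cH^iN)
\]
on each chart and for each $i$. No compatibility between these isomorphisms is required.
\end{definition}

A pure arithmetic complex on a scheme is a direct sum of shifted semisimple modules \cite[\S4.3]{AC}. Projective direct images preserve purity \cite{AC}, and they preserve sums of shifted semisimple algebraic $\cD$-modules \cite{MoT}. Hence, by \ref{completion}, the relation $\leadsto$ is preserved by smooth pullback and by projective direct image.

It is also preserved by tensor product with the pullback of an irreducible connection on $X_{\oK}$ that has a Frobenius structure for some power of $F$. Indeed such a connection is pure after a constant twist \cite{Abe}.

\begin{lemma}\label{summand}
Let $\mathcal Y$ be $\Bun$ or $\Bun\times X$, and let $M\leadsto N$ be modules on $\mathcal Y$. Then $M$ determines $N$ up to isomorphism, and every direct summand of $M$ specializes to a direct summand of $N$.
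\end{lemma}

\begin{proof}
Write a quasi-compact open substack as $U=[S_0/\GL_n]$ with $S_0$ a chart. Pullback along a smooth morphism with geometrically connected fibers is fully faithful on arithmetic modules \cite[\S2.4]{XZ}. Together with \ref{ff}, this gives uniqueness.

Let $M'$ be a summand of $M$. By \ref{ff}, on any chart $S$ we have $M'^\dagger\simeq\res(N_S)$ for a summand $N_S$ of $N|_{S_k}$. The summand $N_{S_0}$ descends to a summand $N'$ of $N|_{U_k}$. For a chart $S$ of $U$, the pullbacks of $N_S$ and $N'$ to $S\times_US_0$ are isomorphic by \ref{ff}. Hence $N_S\simeq N'|_{S_k}$.

By uniqueness, the multiplicities of the simple constituents of $N'$ do not depend on $U$, so $N'$ extends to $\mathcal Y_k$. Each simple constituent of $N$ is fixed by a power of Frobenius and is pure after a constant twist. The same therefore holds for $N'$.
\end{proof}

In particular we may cancel: if $M\oplus M'\leadsto N\oplus N'$ and $M'\leadsto N'$, then $M\leadsto N$.

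\subsection{From integrality to convergence}

\begin{secnumber}\label{ranks}
In this subsection and the next, $S$ is affine with \'etale coordinates, and $S_k$ is geometrically irreducible with generic point $\xi$. Every chart is covered by such schemes after a finite extension of $k$.

Let $M$ be holonomic on $S_L$, and let $r(M)$ be its generic rank as a module on $S_K$. For a coherent $\cD^{(m)}$-lattice $\Lambda$, put $r_m(M)=\dim_{k(\xi)}(\Lambda/p\Lambda)_\xi$. Over the complete discrete valuation ring $\widehat\cO_{S,\xi}$, the module $\Lambda$ is torsion free of rank $r(M)$. So it is the sum of a divisible module and a free module of rank $r_m(M)$. Therefore
\[
r(M)\ge r_0(M)\ge r_1(M)\ge\cdots,
\]
and $r_m(M)=r(M)$ if and only if $\Lambda_\xi$ is finitely generated over $\cO_{S,\xi}$. The number $r_m(M)$ is additive in $M$ and can be computed from any lattice of $M^{(m)}$. We call $M$ \emph{generically integral} if $r_0(M)=r(M)$.
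\end{secnumber}

\begin{prop}\label{frobenius trick}
Let $\pi:Y\to S$ be projective with $Y$ smooth over $R$. Let $\cL$ be a convergent connection on $Y_L$ with a Frobenius structure for some power of $F$. Let $M$ be a direct summand of $\cH^i\pi_+\cL$ which is $\cO$-coherent on $S_L$ and generically integral. Then $M$ is convergent.
\end{prop}

\begin{proof}
Put $P=\cH^i\pi_+\cL$, and let $F_s$ be the $p^s$-Frobenius for which $F_s^*\cL^\dagger\simeq\cL^\dagger$. Frobenius pullback raises the level by $s$ and commutes with direct images (\cite[3.4.4]{Be00}, \cite[\S4.3]{Be02}). This holds from level $0$ on, because $R$ is unramified and $p$ is odd. By \ref{completion},
\[
F_s^*P^{(m)}\simeq P^{(m+s)}\qquad(m\ge0).
\]
Since $F_s^*$ preserves the generic rank of the reduction of a lattice, $r_m(P)$ is periodic in $m$. It is non-increasing, so it is constant. By additivity and monotonicity, $r_m(M)$ is also constant, and hence equal to $r(M)$.

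Thus the $\cD^{(m)}$-lattice generated by a reflexive $\cO$-lattice $\Lambda_0$ lies in some $p^{-n}\Lambda_0$ at $\xi$. By reflexivity it does so everywhere, and so it is $\cO$-coherent.
\end{proof}

\subsection{Characteristic varieties of large connections}

\begin{secnumber}
Let $\varpi$ be a uniformizer of $L$, let $\kappa$ be the residue field, and let $0\ne c\in\varpi\cO_L$. Let $\cD_c$ be the $\cO_L$-algebra generated by functions and by $c$ times vector fields. Then $\cD_c/\varpi$ is the algebra of functions on $T^*S_\kappa$. If $\Lambda$ is a coherent $\cD_c$-lattice in $M$, the support $\Ch_c(M)\subset T^*S_\kappa$ of $\overline\Lambda=\Lambda/\varpi\Lambda$ does not depend on $\Lambda$ (cf.\ \cite{AW}).
\end{secnumber}

\begin{lemma}\label{large}
Suppose that $M$ is holonomic and not generically integral. After enlarging $L$, there is a $c$ such that the fiber of $\Ch_c(M)$ over $\xi$ is finite and contains a nonzero covector.
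\end{lemma}

\begin{proof}
We work over the function field of $S_L$, completed for the Gauss norm. For each coordinate derivation $\partial_i$ choose a cyclic vector $m$, with equation $\partial_i^n+a_1\partial_i^{n-1}+\dots+a_n$. Put $\rho_i=\max(1,\max_j|a_j|^{1/j})$.

If $|c_i|=\rho_i^{-1}$, the vectors $(c_i\partial_i)^jm$ span a lattice stable under $c_i\partial_i$. If $\rho_i>1$, the reduction of $c_i\partial_i$ on this lattice is linear and not nilpotent.

Take $|c|=\min\rho_i^{-1}$. The $c\partial_i$ commute and are power bounded, so $\cD_c$-lattices are finitely generated at $\xi$. The hypothesis forces $|c|<1$. Then some $c\partial_i$ is not topologically nilpotent, and this gives a nonzero covector.
\end{proof}

\begin{lemma}\label{microlocal}
Let $\Gamma$ be a smooth projective $R$-scheme, and let $M$ be a coherent $\cD$-module on $(S\times\Gamma)_L$ with a coherent $\cD_c$-lattice $\Lambda$. Let $\mathcal K$ be the Koszul complex restricting $\overline\Lambda$ to $(T^*S\times\Gamma)_\kappa$, and let $\Sigma$ be the support of its cohomology. Suppose that
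\begin{itemize}
\item $w$ is a generic point of $\Sigma$;
\item $w$ is isolated in the fiber of $\Sigma$ over its image $v\in T^*S_\kappa$;
\item $\mathcal K_w$ has cohomology in only one degree.
\end{itemize}
Then $v\in\Ch_c(\cH^i\pr_{S+}M)$ for some $i$.
\end{lemma}

\begin{proof}
The complex $C=\mathrm R\Gamma(S\times\Gamma,(\Omega_\Gamma^\bullet\otimes\Lambda,c\nabla))$ computes $\pr_{S+}M$ after inverting $p$. Its cohomology is finitely generated over $\cD_c(S)$, as one sees on induced modules. So the torsion in its cohomology is killed by some $\varpi^n$.

The ring $\cD_c/\varpi^j$ is commutative modulo the nilpotent element $\varpi$. Its multiplicative subsets therefore satisfy the Ore condition, and its modules localize exactly to sheaves on the cotangent bundle. Suppose the conclusion fails. Then the torsion free quotients of the $H^i(C)$, reduced modulo $\varpi^j$, vanish at $v$. So the cohomology of $(C\otimes^{\mathrm L}\cO_L/\varpi^j)_v$ is killed by $\varpi^{2n}$ for every $j$.

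On the other hand, localizing $\Lambda/\varpi^j$ turns $(\Omega^\bullet_\Gamma\otimes\Lambda/\varpi^j,c\nabla)$ into a complex $\mathcal K_j$ of sheaves on $T^*(S\times\Gamma)_\kappa$. It is flat over $\cO_L/\varpi^j$, its reduction is $\mathcal K$, and its cohomology is supported on $\Sigma$. We have
\[
(C\otimes^{\mathrm L}\cO_L/\varpi^j)_v\simeq\mathrm R\Gamma(\Sigma\times_{T^*S_\kappa}\Spec\cO_v,\ \mathcal K_j).
\]
For $j=1$ this is localization of quasi-coherent cohomology, and the general case follows by d\'evissage.

By hypothesis $w$ is an open and closed point of the space on the right. So $(\mathcal K_j)_w$ is a direct summand. Its reduction has nonzero cohomology in exactly one degree, so its cohomology is a nonzero flat $\cO_L/\varpi^j$-module. This is a contradiction for $j>2n$.
\end{proof}

\section{Smooth models over $R$}

\subsection{Hecke correspondences}

\begin{secnumber}\label{galleries}
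Let $\lambda$ be a dominant coweight. In the standard apartment of $G((z))$, the segment $[0,\lambda]$ meets a sequence of facets. Its break points give parahoric subgroups $P_0,\dots,P_m$, and the open intervals between them give parahoric subgroups $Q_i\subset P_i\cap P_{i+1}$. Here $P_0=L^+G$ and $P_m$ is its conjugate by $z^\lambda$.

The gallery variety
\[
\Gamma_\lambda=P_0\times^{Q_0}P_1\times^{Q_1}\cdots\times^{Q_{m-2}}P_{m-1}/Q_{m-1}
\]
is a smooth projective $R$-scheme of relative dimension $\langle2\rho,\lambda\rangle$. It is an equivariant resolution of the Schubert variety $\mathrm{Gr}_{\le\lambda}$, and is an isomorphism over the open orbit (Contou-Carr\`ere; see \cite{GL}).

Let $Y_\lambda$ classify a point $x\in X$ together with a chain of torsors having these parahoric level structures at $x$. The two ends of the chain give maps $p_1,p_2:Y_\lambda\to\Bun$. Both $(p_1,x)$ and $(p_2,x)$ are towers of flag bundles over $\Bun\times X$. They are smooth and projective, and are products over suitable charts. We put $T_\lambda=(p_2,x)_+p_1^*$.

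In both the de Rham and the arithmetic theory, the decomposition theorem gives
\begin{equation}\label{triangular}
T_\lambda(M)\simeq\Hk_{V_\lambda}(M)\oplus\bigoplus_{\mu<\lambda,\ j}\Hk_{V_\mu}(M)[j]^{\oplus n_{\mu j}}
\end{equation}
on charts, for $M$ semisimple or pure respectively. Here $n_{\mu j}$ is the multiplicity of $\IC_\mu[j]$ in the direct image of the constant module of $\Gamma_\lambda$.

These multiplicities are the same in both theories. Indeed, the weight functors \cite[\S3.4]{XZ} express $\sum_\mu n_{\mu j}\dim V_\mu(\nu)$ through the dimensions of the attracting cells of the torus fixed points of $\Gamma_\lambda$ above $z^\nu$. These dimensions do not depend on the characteristic, and the characters of the $V_\mu$ are linearly independent.
\end{secnumber}

For an irreducible connection $\cL$ on $X_{\oK}$ with a Frobenius structure for some power of $F$, we put $\Av_{V,\cL}(M)=\pr_{\Bun+}(\Hk_V(M)\otimes\cL^\vee)$.

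\begin{lemma}\label{hecke}
If $M\leadsto N$ on $\Bun$, then $\Hk_V(M)\leadsto\Hk_V(N)$ and $\Av_{V,\cL}(M)\leadsto\Av_{V,\cL}(N)$.
\end{lemma}

\begin{proof}
We have $T_\lambda(M)\leadsto T_\lambda(N)$, since $T_\lambda$ is a smooth pullback followed by a projective direct image. The first assertion follows from \eqref{triangular} by induction on $\lambda$ and cancellation in each degree. The second follows from the first.
\end{proof}

\subsection{Blowing up deep Harder--Narasimhan strata}

\begin{secnumber}\label{boxes}
Let $\alpha_i$ be the simple roots and $\omega_i$ the fundamental weights. For a rational coweight $\eta$, let $U_\eta\subset\Bun$ be the open substack where the Harder--Narasimhan type $\theta$ satisfies $\theta\le\eta$ (see \cite{DG,Sch}). Put $\theta_0=(2g-2)\check\rho$ and $U_0=U_{\theta_0}$.

Following \cite{DG}, we exhaust $\Bun$ by a chain $U_0\subset U_1\subset\cdots$ in which each step has the form
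\[
U^\circ\subset U=U_\eta,\qquad Z=U-U^\circ=\{\langle\omega_i,\theta\rangle=\langle\omega_i,\eta\rangle\},\qquad\langle\alpha_i,\eta\rangle>2g-2 .
\]
To construct it, let $\eta'=\theta_0+2n\check\rho$ and $\eta=\eta'+\sum c_j\check\alpha_j\ne\eta'$ with $c_j\ge0$. By positive definiteness there is an $i$ with $c_i>0$ and $\langle\alpha_i,\eta-\eta'\rangle>0$. We lower $c_i$ by one step in a lattice containing all Harder--Narasimhan types. Repeating this leads from $\theta_0+2(n+1)\check\rho$ down to $\eta'$.

Fix such a step. Let $\mathsf P,\mathsf P^-$ be the opposite maximal parabolic subgroups attached to $i$. Let $\mathsf M$ be their Levi subgroup and $\mathfrak n,\mathfrak n^-$ their nilradicals. Let $\mathcal M\subset\Bun_{\mathsf M}$ be the open substack of bundles of type $\theta\le\eta$ with $\langle\omega_i,\theta\rangle=\langle\omega_i,\eta\rangle$. Such a $\theta$ is dominant for $G$, and $\langle\alpha,\theta\rangle>2g-2$ for every root $\alpha$ of $\mathfrak n$.

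Since $p>2h-2$, the subquotients of $\fg$ are representations of low height of every Levi subgroup. So they take semistable bundles to semistable bundles \cite{IMP}. Consequently
\begin{equation}\label{vanishing}
H^1(X,\mathfrak n_E)=0,\qquad H^0(X,\mathfrak n^-_E)=0\qquad(E\in\mathcal M).
\end{equation}

Let $\mathcal P=\Bun_{\mathsf P}\times_{\Bun_{\mathsf M}}\mathcal M$. For a smooth affine atlas $S\to\mathcal M$, let $\cV=\Bun_{\mathsf P^-}\times_{\Bun_{\mathsf M}}S$. By \eqref{vanishing}, $\mathcal P\to\mathcal M$ is a gerbe under a unipotent group and $\cV\to S$ is a tower of affine bundles. Conjugation by the inverse of the $i$-th fundamental coweight defines an action of $\Gm$ which contracts $\cV$ onto its zero section $S$. After refining $S$,
\[
\cV=\Spec B,\qquad B=\cO(S)[x_1,\dots,x_n],\qquad\deg x_j=w_j>0 .
\]
The map $\cV\to\Bun$ is $\Gm$-invariant, and it is smooth by \eqref{vanishing}. It lands in $U$, because $U$ is open and contains the image of $S$.
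\end{secnumber}

\begin{lemma}\label{stratum}
The map $\mathcal P\to U$ is a closed immersion with image $Z$. Its pullback to $\cV$ is the zero section.
\end{lemma}

\begin{proof}
A geometric point of $\mathcal P$ is the coarsening of the canonical reduction of its induced bundle. So the map is universally injective, with image $Z$. It is unramified by \eqref{vanishing}.

To see that it is proper, extend a reduction over a valuation ring to Drinfeld's compactification. A nonzero defect would give a $\mathsf P$-reduction of $\omega_i$-degree $>\langle\omega_i,\eta\rangle$, which no bundle in $U$ has. So the limit is a $\mathsf P$-reduction of the same degree, and it lies in $\mathcal P$.

In $\mathcal P\times_U\cV$, the locus where the two reductions are everywhere transverse is open and equals $S$. Thus the preimage of $Z$ is a $\Gm$-stable closed subscheme of $\cV$ containing $S$ as an open subscheme. By contraction it equals $S$.
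\end{proof}

\begin{prop}\label{retraction}
There is a weighted blow-up $\widetilde U\to U$ along $Z$, and a smooth morphism $\widetilde U\to U^\circ$ which is the identity over $U^\circ$.
\end{prop}

\begin{proof}
For $a\in\mathbb Z$, let $J_a\subset B$ be the ideal generated by the elements of degree $\ge a$. The scheme $\cV\times_U\cV=\Spec C$ is affine, and the diagonal action of $\Gm$ grades $C$. Let $q_1,q_2$ be its projections to $\cV$.

By \ref{stratum}, $\Spec C/q_1^*(J_1)C=S\times_{\mathcal P}S$ parametrizes isomorphisms of split $\mathsf P$-bundles. On it, $\Gm$ contracts in the opposite direction. So $C/q_1^*(J_1)C$ lives in degrees $\le0$. We claim that
\begin{equation}\label{weights}
f\in C\text{ homogeneous of degree }\ge a\quad\Longrightarrow\quad f\in q_1^*(J_a)C .
\end{equation}
This is clear for $a\le0$. For $a\ge1$ we can write $f=\sum q_1^*(x_j)f_j$ with $\deg f_j\ge a-w_j$, and we conclude by induction on $a$. The same holds for $q_2$. Therefore $q_1^*(J_a)C=q_2^*(J_a)C$, and the $J_a$ descend to ideals $I_a$ on $U$, equal to the unit ideal off $Z$.

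Let $\widetilde U$ be the quotient by $\Gm$ of the complement of the vanishing locus of $\bigoplus_{a>0}I_at^{-a}$ in $\Spec_U\bigoplus_{a\in\mathbb Z}I_at^{-a}$. It is smooth over $R$ and proper over $U$, and its relative stabilizers are subgroups of the $\mu_{w_j}$.

Put $B'=\bigoplus J_at^{-a}$ and $C'=\bigoplus(J_aC)t^{-a}$. The rule $f\mapsto t^{-\deg f}f$ defines a ring homomorphism $B\to B'$, and by \eqref{weights} also a ring homomorphism $C\to C'$. These commute with $q_1^*$ and $q_2^*$. The first identifies $\Spec B'$ with $\mathbb A^1\times\cV$, so that the structure map is $(t,v)\mapsto t\cdot v$ and the new map is $(t,v)\mapsto v$.

The new map gives a $\Gm$-invariant morphism $\Spec B'\to\cV\to U$. The morphism $\Spec C'\to\cV\times_U\cV$ is an invariant isomorphism between its two pullbacks. Where $t\ne0$, these are the structure map to $U$ and its canonical descent datum. The cocycle condition therefore holds everywhere, by density and because the diagonal of $U$ is separated.

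We obtain a morphism $\widetilde U\to U$ extending the identity of $U^\circ$. Near the exceptional divisor it is induced by the projection $\mathbb A^1\times(\cV-S)\to\cV-S$. So it is smooth and lands in $U^\circ$.
\end{proof}

\begin{coro}\label{extension}
Let $Y_0\to U_0$ be projective, with $Y_0$ smooth over $R$. It extends to a representable morphism $Y\to\Bun$, projective over each $U_n$, with $Y$ smooth over $R$.
\end{coro}

\begin{proof}
It suffices to extend a projective $Y^\circ\to U^\circ$, with $Y^\circ$ smooth, across one step of the chain. Form $\widetilde Y=\widetilde U\times_{U^\circ}Y^\circ$ using the retraction. It is smooth over $R$ and projective over $\widetilde U$, and it equals $Y^\circ$ over $U^\circ$.

Over a chart of $U$, it is a smooth tame stack with diagonalizable stabilizers. By Bergh's theorem \cite[Theorem 1.2]{Bg}, such a stack has a sequence of smooth stacky blow-ups whose final coarse space is smooth over $R$. The sequence is functorial for smooth stabilizer preserving morphisms. It therefore descends to $\widetilde Y$, and it is trivial over $U^\circ$.

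We take the final coarse space relative to $U$. It is projective over $U$, because each blow-up has a relatively ample line bundle, and a power of this bundle descends to the coarse space.
\end{proof}

\subsection{A Whittaker cycle}

\begin{secnumber}\label{cycle}
Let $\mathsf T\subset\mathsf B$ be a maximal torus and a Borel subgroup of $G$. Since $G$ is adjoint, the simple roots identify $\mathsf T$ with $\Gm^l$. Let $\mathcal W$ be the stack of $\mathsf B$-bundles whose $\mathsf T$-bundle is locally on the base isomorphic to $\check\rho(\Omega^1_X)$. It is closed in the stratum of type $\theta_0$. That stratum is closed in $U_0$ by the proof of \ref{stratum}.

The extension classes of the simple roots lie in $H^1(X,\Omega^1_X)$ and define a map $\mathcal W\to[\mathbb A^l/\mathsf T]$. This is a gerbe under a unipotent group, because $H^1(X,(\Omega^1_X)^{\otimes j})=0$ for $j\ge2$. Let $Y_0\subset U_0$ be the fiber over the origin, and let $Y\to\Bun$ be an extension given by \ref{extension}.

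We denote by $\Delta$, $\Delta^{\rm rig}$ and $\Delta^\ell$ the direct images of the constant module of $Y$ in the de Rham, arithmetic and $\ell$-adic theories. Then $\Delta\leadsto\Delta^{\rm rig}$.
\end{secnumber}

\begin{lemma}\label{period}
Let $A$ be a cuspidal de Rham or $\ell$-adic complex on $\Bun$. Then $A$ is the $*$-extension of its restriction to $U_0$. The complex $\RHom(\Delta,A)$, respectively $\RHom(\Delta^\ell,A)$, is the first Whittaker coefficient of $A$, up to a shift depending only on $G$ and $g$.
\end{lemma}

\begin{proof}
At each step of \ref{boxes}, the direct image of $A|^!_Z$ along the unipotent gerbe $\mathcal P\to\mathcal M$ is a constant term of $A$. So $A|^!_Z=0$, which gives the first assertion. It follows that $\RHom(\Delta,A)$ is the cohomology of $A|^!_{Y_0}$, up to a shift.

The complex $A|^!_{\mathcal W}$ comes from a $\mathsf T$-equivariant complex on $\mathbb A^l$. By cuspidality, the direct image of this complex along each coordinate direction vanishes. By contraction, so does its $*$-restriction to each coordinate hyperplane. It is therefore the extension by zero of a constant complex on the open orbit.

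By the K\"unneth formula it remains to consider the extension by zero of the constant sheaf from $\Gm$ to $\mathbb A^1$. Its cohomology twisted by the exponential, and the equivariant cohomology of its costalk at $0$, are both one dimensional.
\end{proof}

\section{Automorphic $F$-isocrystals}

\subsection{Realization in a Gauss--Manin system}

\begin{secnumber}\label{GLC}
We recall the results we use in characteristic zero (\cite{GLC}, especially paper I, \S6, and \cite{FR}). We fix a theta characteristic to remove the half twist. Let $\LS$ be the stack of $\cG$-connections on $X_{\oK}$.

The Hecke functors extend to an action of $\mathrm{QCoh}(\LS)$ on $\cD$-modules on $\Bun_{\oK}$. There is a $\mathrm{QCoh}(\LS)$-linear equivalence between this category and $\mathrm{IndCoh}_{\rm Nilp}(\LS)$.

Let $\sigma$ be irreducible, with finite automorphism group $Z_\sigma$. The skyscraper sheaf at $\sigma$ corresponds, after a fixed shift, to the eigenmodule $A_\sigma$. This module is holonomic and cuspidal, has nilpotent singular support and generic rank $r$, and has a one dimensional Whittaker coefficient. It decomposes as $\bigoplus_\nu A_{\sigma,\nu}^{\oplus\dim\nu}$, where $\nu$ runs over the irreducible representations of $Z_\sigma$ and the $A_{\sigma,\nu}$ are simple. They generate the subcategory of objects supported set-theoretically at $\sigma$.

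From now on $\sigma$ is as in \ref{thm A}. The $\sigma_V$ are semisimple, and Frobenius permutes their irreducible constituents. So each constituent has a Frobenius structure for some power of $F$.
\end{secnumber}

\begin{prop}\label{GM}
Each $A_{\sigma,\nu}$ is a direct summand of some $\cH^i\pi_+\cL'$, where
\begin{itemize}
\item $\pi:Y'\to\Bun$ is projective over each $U_n$, and $Y'$ is smooth over $R$;
\item $\cL'$ is a tensor product of pullbacks of constituents of the $\sigma_V$ along morphisms $Y'\to X$.
\end{itemize}
\end{prop}

\begin{proof}
Apply any finite sequence of functors $\Av_{V,\cL}$ to $\Delta$, with each $\cL$ a constituent of some $\sigma_{V'}$. By \eqref{triangular} and base change, the result is a direct summand of a sum of complexes $\pi_+\cL'$. Here $Y'$ is an iterated fiber product of $Y$ with correspondences $Y_\lambda$, and it is smooth because the maps $p_1$ are. The cohomology modules of $\pi_+\cL'$ are semisimple. So it suffices to find $A_{\sigma,\nu}$ as a constituent of such an iterate.

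The functor $\Av_{V,\cL}$ is the action of a perfect complex $\cC_{V,\cL}$ on $\LS$, whose fiber at $\tau$ is $\mathrm R\Gamma_{\rm dR}(X,\tau_V\otimes\cL^\vee)[1]$. This fiber has odd cohomology of dimension
\[
u(\tau)=\dim\Hom(\cL,\tau_V)+\dim\Hom(\tau_V,\cL).
\]
Its even cohomology has dimension $e+u(\tau)$, where $e=(2g-2)\dim V\cdot\operatorname{rank}\cL$.

Suppose that $\cL$ has multiplicity $a>0$ in $\sigma_V$. Apply to $\cC_{V,\cL}$ the Schur functor of the rectangle with $e+2a$ rows of length $2a$. By the hook theorem for super vector spaces \cite{BR}, the fiber of the result at $\tau$ is nonzero if and only if $u(\tau)\ge2a$.

Let $\Pi$ be the tensor product of these complexes, where $V$ is either a fixed faithful representation or the adjoint representation, and $\cL$ runs over the constituents of $\sigma_V$. The support of $\Pi$ contains $\sigma$. If $\tau$ lies in the support, then each $\cL$ occurs at least $a$ times among the composition factors of $\tau_V$. Comparing ranks, it occurs exactly $a$ times. Then $\dim\Hom(\cL,\tau_V)=a$, and so $\tau_V\simeq\sigma_V$ for both $V$.

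Such a $\tau$ has reductive monodromy with finite centralizer, so it is irreducible. There are finitely many such $\tau$, by Richardson's theorem \cite{Ri} applied to $\cG\subset\GL(V)$. Hence $\Pi=\bigoplus\Pi_\tau$ with $\Pi_\tau$ supported at $\tau$. By adjunction and \ref{period},
\[
\RHom(\Pi_\sigma\otimes\Delta,A_\sigma)\simeq\RHom(\Delta,A_\sigma)\otimes(\Pi|_\sigma)^\vee\ne0 .
\]
So $\Pi_\sigma\otimes\Delta$ is nonzero, and its constituents are among the $A_{\sigma,\nu}$. It is a direct summand of an iterate as above. This proves the proposition for one $\nu$.

For any other $\nu'$, choose $V$ with $\Hom_{Z_\sigma}(\nu',\nu\otimes V)\ne0$. Then $\Hk_V(A_{\sigma,\nu})$ has a summand $A_{\sigma,\nu'}\boxtimes\cL$, where $\cL$ is a constituent of $\sigma_V$. So $A_{\sigma,\nu'}$ occurs in $\Av_{V,\cL}(A_{\sigma,\nu})$.
\end{proof}

\subsection{Generic integrality}

Since $p$ does not divide the order of the Weyl group, we may identify $\fg$ with its dual by an invariant form. Points of $T^*\Bun$ are then pairs $(E,\phi)$ with $\phi\in H^0(X,\fg_E\otimes\Omega^1_X)$. The global nilpotent cone in $T^*\Bun_k$ has dimension at most $\dim\Bun_k$ \cite[Appendix D]{AGKRRV}. As it is conic, the generic bundle in each component of $\Bun_k$ is very stable.

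\begin{lemma}\label{Lie}
Let $\phi_0\in\fg$ be a non-nilpotent element over an algebraically closed field of characteristic $p$. There is a cocharacter $\lambda$, with weight decomposition $\fg=\bigoplus\fg_j$, such that $\phi_0\in\fg_0$, $\ad\phi_0$ is invertible on $\fg_j$ for $j\neq0$, and $(d\lambda,\phi_0)\ne0$.
\end{lemma}

\begin{proof}
We may assume that the semisimple part $s\ne0$ of $\phi_0$ lies in $\operatorname{Lie}\mathsf T$. Its centralizer is the Lie algebra of a Levi subgroup $\mathsf M$. By the hypothesis on $p$, $\operatorname{Lie}\mathsf T$ is spanned by the coroots of $\mathsf M$ and the central cocharacters of $\mathsf M$.

The element $s$ is orthogonal to the coroots. So $(d\lambda,s)\ne0$ for some central cocharacter $\lambda$. The nilpotent part of $\phi_0$ is orthogonal to $d\lambda$, and $\ad\phi_0$ is invertible on $\fg/\operatorname{Lie}\mathsf M$.
\end{proof}

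\begin{prop}\label{integral}
The module $A=A_\sigma$ is generically integral on every chart of $\Bun$ as in \ref{ranks}.
\end{prop}

\begin{proof}
Suppose not, and choose $c$ as in \ref{large}.

\emph{Step 1: a Higgs field.} Over a large quasi-compact open substack of $\Bun$, choose a coherent $\cO$-submodule over $\cO_L$ which generates $A$. On each chart, let $\Lambda$ be the $\cD_c$-lattice it generates. These lattices are compatible with smooth pullback. For a vector field $\partial$ vertical over $\Bun$, the operator $c\partial$ acts by zero on $\overline\Lambda$. So the $\overline\Lambda$ come from a coherent sheaf $\overline A$ on $T^*\Bun_\kappa$.

By \ref{large}, the support of $\overline A$ has a generic point $(E,\phi)$ with $E$ a generic bundle and $\phi\ne0$. As $E$ is very stable, $\phi$ is not nilpotent.

\emph{Step 2: a Hecke modification.} Extend scalars so that the generic point of $X$ becomes a geometric point $x$, with local coordinate $z$. Apply \ref{Lie} to $\phi(x)$. Since $\ad\phi(x)$ is invertible on $\fg/\fg_0$, successive approximation gives a trivialization of $E$ on the formal disc in which $\phi\in\fg_0[[z]]\,dz$. Let $E'$ be the modification of $E$ by $z^\lambda$. Then $\phi$ is regular on $E'$ as well.

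We write $Y_\lambda$ for the correspondence attached to the dominant conjugate of $\lambda$. Let $\mathcal N\subset T^*Y_{\lambda,\kappa}$ be the locus of covectors which are pulled back both along $p_1$ and along $(p_2,x)$. It comes with maps
\[
\alpha:\mathcal N\to T^*\Bun_\kappa\times X_\kappa,\qquad\beta:\mathcal N\to T^*\Bun_\kappa\times T^*X_\kappa .
\]
Over the open stratum of the Hecke stack, a point of $\mathcal N$ is a modification together with a Higgs field regular on both bundles (cf.\ \cite{NY}, \cite[\S20]{AGKRRV}). So $(E,E',x,\phi)$ is a point $w$ of $\mathcal N$.

Move $x$ while keeping $E$ and its trivialization fixed. This deforms $E'$ by the class of $\pm d\lambda/z$. Pairing with $\phi$ shows that the $T^*X$-component of $\beta(w)$ is $\pm(d\lambda,\phi(x))$, which is nonzero.

Both $\alpha$ and $\beta$ are quasi-finite at $w$. Indeed, the tangent space at $w$ to the fiber of $\alpha$ is the kernel of $\ad\phi$ on
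\[
\bigoplus_{j>0}\fg_j[[z]]/z^j\fg_j[[z]],
\]
and this kernel is zero. For $\beta$, exchange $E$ with $E'$ and $\lambda$ with $-\lambda$.

\emph{Step 3: the direct image.} Choose an affine chart $S$ of $\Bun\times X$ through the image of $w$, over which $(p_2,x)$ is a product $S\times\Gamma\to S$. Replace $w$ by a generic point of its preimage in the chart. We apply \ref{microlocal} to $p_1^*A$, with the lattice of step 1.

The support $\Sigma$ is the preimage under $\alpha$ of $\operatorname{supp}(\overline A)\times X_\kappa$. The point $\alpha(w)$ is generic in this set and $\alpha$ is quasi-finite at $w$. So $w$ is a generic point of $\Sigma$. It is isolated in its fiber over $T^*S_\kappa$, because $\beta$ is quasi-finite at $w$.

Let $n=\langle2\rho,\lambda\rangle=\dim\Gamma_\kappa$. The stalk $\overline\Lambda_w$ is a smooth pullback of the finite length module $(\overline A\boxtimes\cO_X)_{\alpha(w)}$. Before passing to the chart, $w$ is a closed point of a fiber of $(p_1,x)$, and this fiber has dimension $n$. So $\overline\Lambda_w$ is Cohen--Macaulay of dimension $n$. The complex $\mathcal K_w$ is its Koszul complex for $n$ elements and has cohomology of finite length. These elements therefore form a regular sequence.

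By \ref{microlocal}, $\beta(w)$ lies in $\Ch_c$ of a cohomology module of $T_\lambda(A)$. By \eqref{triangular}, this module is a sum of modules $A\boxtimes\sigma_V$. Now $\sigma_V$ has an $\cO$-coherent $\cD^{(0)}$-lattice, and $c\partial_z$ acts by zero on its reduction. So $\Ch_c(A\boxtimes\sigma_V)$ lies in the zero section of $T^*X_\kappa$. This contradicts step 2.
\end{proof}

\begin{secnumber}\label{proof A}
\emph{Proof of theorem \ref{thm A}.} On a chart of $\Bun^{\rm vs}$, each $A_{\sigma,\nu}$ is $\cO$-coherent. It is generically integral by \ref{integral}. So it is convergent by \ref{GM} and \ref{frobenius trick}. This proves (i).

In \ref{GM}, the complex $\pi_+\cL'$ specializes to the corresponding arithmetic direct image. By \ref{summand}, $A_\sigma$ specializes to a unique semisimple module $\cA_\sigma$.

We show that every simple summand $N$ of $\cA_\sigma$ is nonzero on $U_0$. Otherwise, at some step of \ref{boxes}, $N|_U$ is nonzero and supported on $Z$. By the Berthelot--Kashiwara theorem, the sections of $\res(N)$ on the chart $\cV$ are series $\sum q_a\partial_x^a$, whose coefficients lie in a module on $\widehat S$. The Euler field $\sum w_jx_j\partial_{x_j}$ acts on $q_a\partial_x^a$ by $-\sum w_j(a_j+1)$. So its eigenvectors are finite sums, and they are killed by a power of the ideal $(x_1,\dots,x_n)$.

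By equivariance, $A_\sigma|_{\cV}$ is generated by eigenvectors of the Euler field. Hence its image in $\res(N)$ is an algebraic $\cD$-module supported on the zero section. But $A_\sigma$ is semisimple, and by \ref{period} none of its summands is supported on $Z$. So the image is zero. This is absurd, since $\res(N)$ is a nonzero quotient of $A_\sigma^\dagger$.

Thus $\cA_\sigma$ is the intermediate extension of its restriction to $U_0$. It has finite length, and a pure Frobenius structure on $U_0$ extends to it. On $\Bun_k^{\rm vs}$ it is smooth by (i). This proves (ii).

Finally, $\Hk_V(A_\sigma)\simeq A_\sigma\boxtimes\sigma_V$ specializes to $\cA_\sigma\boxtimes\sigma_V$, and by \ref{hecke} also to $\Hk_V(\cA_\sigma)$. Assertion (iii) follows from uniqueness in \ref{summand}.\qed
\end{secnumber}

\section{Frobenius traces}

\subsection{Companions}

\begin{secnumber}
In this section $\sigma$ has Zariski dense monodromy. Then $Z_\sigma$ is the center of $\cG$, and the simple summands of $A_\sigma$ are its restrictions $A^\gamma$ to the connected components of $\Bun$. We write $A^\gamma\leadsto\cA^\gamma$.

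By Drinfeld's theorem \cite{Dr}, $(\sigma,\varphi)$ has an $\ell$-adic $\cG$-valued companion $\sigma_\ell$, with dense geometric monodromy. We fix $\sqrt q$. All $\sigma_V$ and $\sigma_{\ell,V}$ are pure of weight zero.

Every simple arithmetic module with Frobenius structure has a companion, which is a simple perverse Weil sheaf with the same trace functions. This follows from \cite{AE} on the smooth locus of the support, and from \cite[4.3.11]{AC} for the intermediate extension. On $\Bun_k$ we apply it to a presentation by a $\GL_n$-torsor.

By the \v Cebotarev theorem, passing to companions is injective on geometric isomorphism classes. Moreover, if a pure arithmetic complex and a pure $\ell$-adic complex have the same trace functions, then their simple constituents correspond with multiplicities. They do so degree by degree, since the weights separate the degrees.
\end{secnumber}

\begin{secnumber}\label{ladic}
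We use the following $\ell$-adic results on $\Bun_{\overline k}$.

(a) A sheaf whose Hecke transforms are lisse along $X$ has nilpotent singular support. The category of sheaves with nilpotent singular support is a direct sum of blocks, indexed by semisimple $\cG$-local systems $\tau$. On the block of $\tau$, the constituents of $\Hk_V$ in the direction of $X$ are among those of $\tau_V$ \cite[\S14]{AGKRRV}.

(b) A nonzero block is equivalent to the corresponding spectral category. The equivalence is compatible with Frobenius and with Whittaker coefficients, and it is obtained from characteristic zero by the exact functor of nearby cycles \cite{GR}.

So if the block of $\sigma_\ell$ is nonzero, it contains a cuspidal perverse Weil eigensheaf $A_\ell$. Its simple perverse objects are the restrictions $A_\ell^\gamma$ to the connected components. The Whittaker coefficient of $A_\ell$ is one dimensional and lies in the same degree as that of $A_\sigma$.
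\end{secnumber}

\begin{lemma}\label{isotypic}
The block of $\sigma_\ell$ is nonzero. There is an integer $n\ge1$ such that, for every $\gamma$, the companion of $\cA^\gamma$ is geometrically isomorphic to $(A_\ell^\gamma)^{\oplus n}$.
\end{lemma}

\begin{proof}
Let $B$ be the companion of $\cA_\sigma$, over a finite extension of $k$. It is nonzero by \ref{thm A}(i). By \ref{thm A}(iii), the trace formula and purity, we have $\Hk_V(B)\simeq B\boxtimes\sigma_{\ell,V}$ geometrically.

Suppose that $B$ has a nonzero component in the block of $\tau$. For irreducible $V$, the local system $\sigma_{\ell,V}$ is irreducible, so \ref{ladic}(a) gives $\tau_V\simeq\sigma_{\ell,V}$. Hence $\tau$ is dense, and differs from $\sigma_\ell$ by an automorphism of $\cG$ which fixes every irreducible representation. Such an automorphism is inner, so $\tau\simeq\sigma_\ell$.

By \ref{ladic}(b), $B\simeq\bigoplus(A_\ell^\gamma)^{\oplus n_\gamma}$. The Hecke functors permute the components transitively, so the Hecke property shows that $n_\gamma$ does not depend on $\gamma$.
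\end{proof}

\subsection{Multiplicity one}

\begin{prop}\label{one}
We have $n=1$.
\end{prop}

\begin{proof}
Let $V$ be irreducible with regular highest weight. Put $\cC=\cC_{V,\sigma_V}$, and choose $d>(2g-2)(\dim V)^2$. Let $P$, $P^{\rm rig}$ and $P^\ell$ be obtained by applying $\Av_{V,\sigma_V}$ (respectively $\Av_{V,\sigma_{\ell,V}}$) $d$ times to $\Delta$, $\Delta^{\rm rig}$ and $\Delta^\ell$. Then $P\leadsto P^{\rm rig}$ by \ref{hecke}. The complexes $P^{\rm rig}$ and $P^\ell$ are pure and have the same trace functions.

By \ref{period} and \ref{ladic}, both $\RHom(\Delta,A_\sigma)$ and $\RHom(\Delta^\ell,A_\ell)$ are one dimensional, in the same degree $b$. By adjunction,
\[
\RHom(P,A_\sigma)\simeq\RHom(\Delta,A_\sigma)\otimes(\cC|_\sigma^\vee)^{\otimes d}.
\]
The complex $\cC|_\sigma^\vee$ lives in degrees $-1,0,1$, and its cohomology in degree $-1$ is a line. So the lowest cohomology of $\RHom(P,A_\sigma)$ is a line in degree $b-d$. The same computation gives
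\begin{equation}\label{upper}
\dim\Hom(P^\ell,A_\ell[b-d])=1 .
\end{equation}

The $d$-th tensor power of a line of odd degree equals its $d$-th exterior power. So the lowest de Rham class comes from the direct summand $\bigwedge^d\cC\otimes\Delta$ of $P$.

By the choice of $d$, the complex $\bigwedge^d\cC$ is supported where $u(\tau)>0$, that is, where $\tau_V\simeq\sigma_V$. Since $V$ is faithful on the Lie algebra, this is a finite set of connections with dense monodromy. Let $Q$ be the summand of $\bigwedge^d\cC\otimes\Delta$ supported at $\sigma$. Its constituents are among the $A^\gamma$, and $\RHom(Q,A_\sigma)$ begins in degree $b-d$. So the top cohomology of $Q$ lies in degree $d-b$, and some $A^\gamma$ is a direct summand of $\cH^{d-b}P$.

By \ref{summand}, $\cA^\gamma$ is a direct summand of $\cH^{d-b}P^{\rm rig}$. By \ref{isotypic}, $A_\ell^\gamma$ occurs at least $n$ times in $\cH^{d-b}P^\ell$.

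The group in \eqref{upper} can be computed on $U_0$, by \ref{period}. There $P^\ell$ is a direct sum of shifted simple perverse sheaves, by the decomposition theorem for stacks with affine stabilizers \cite{Sun}. Hence \eqref{upper} gives $n\le1$.
\end{proof}

\begin{secnumber}\label{proof B}
\emph{Proof of theorem \ref{thm B}.} By \ref{isotypic} and \ref{one}, each $\cA^\gamma$ is simple with companion $A_\ell^\gamma$. This proves (i).

The sheaf $A_\ell^\gamma$ has a Weil structure over $k$. So $F^*\cA^\gamma$ and $\cA^\gamma$ have geometrically isomorphic companions, and they are isomorphic. Choose a Frobenius structure on $\cA^\gamma$ over $k$. Its companion is a Weil structure on $A_\ell^\gamma$, which differs from the Whittaker normalized one by a scalar. After rescaling on each component, $\cA_\sigma$ and $A_\ell$ have the same trace functions over all finite extensions of $k$.

For irreducible $V$, the modules $\Hk_V(\cA_\sigma)$ and $\cA_\sigma\boxtimes\sigma_V$ are isomorphic, are simple on each component, and have the same trace functions. So their Frobenius structures agree. Taking direct sums proves (ii).

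Finally, $f_\sigma$ is the trace function of the cuspidal Weil eigensheaf $A_\ell$. So it is a cusp form with the stated Hecke eigenvalues. Its first Whittaker coefficient is the trace of Frobenius on a line, and is therefore nonzero. This proves (iii).\qed
\end{secnumber}

\end{document}
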